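\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[subsection]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\cd}{\mathrm{cd}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\T}{\mathcal T}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}

\begin{document}

\title{Finiteness properties of simple groups of finite cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 2$ be an integer. We construct simple groups of finite cohomological dimension which are of type $\F_n$ and not of type $\FP_{n+1}$, and others which are of type $\FP_n$ and not finitely presented. The dimension can be any integer $\geq n+2$. The groups are amalgams of Burger-Mozes groups with an overgroup of a Bestvina-Brady group. They are simple because they embed in the commensurator of a free group.
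\end{abstract}

\noindent{\bf Introduction}\\
Let $G$ be a group and let $R$ be a non-zero commutative ring. The group $G$ is of type $\F_n$ if it has a classifying space with finite $n$-skeleton. It is of type $\FP_n(R)$ if the trivial $R[G]$-module $R$ has a projective resolution which is finitely generated in degrees $\leq n$. We write $\FP_n$ for $\FP_n(\Z)$, and $\cd G$ for the cohomological dimension of $G$ over $\Z$. For $n\geq 2$, type $\F_n$ means finitely presented and of type $\FP_n$. A group of finite cohomological dimension is torsion-free.

Bestvina and Brady, \cite{BB}, attached to each finite flag complex $L$ a group $\BB(L)$ of finite cohomological dimension, and proved:
\begin{equation}\label{BB}
\begin{array}{lcl}
\BB(L) \textrm{ is of type } \FP_n(R) & \Longleftrightarrow & \widetilde H_i(L,R)=0 \textrm{ for all } i<n,\\
\BB(L) \textrm{ is finitely presented} & \Longleftrightarrow & L \textrm{ is simply connected}.
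\end{array}
\end{equation}

The corresponding examples among simple groups are much more recent. Skipper, Witzel and Zaremsky, \cite{SWZ}, found simple groups of type $\F_n$ and not of type $\FP_{n+1}$, for every $n$. Llosa Isenrich, Schesler and Wu, \cite{LSW}, found simple groups of type $\FP_n$, and even $\FP_\infty$, which are not finitely presented. All these groups contain a Higman-Thompson group. Hence they contain every finite group and a free abelian group of infinite rank, and their cohomological dimension is infinite over every ring.

The simple groups of Burger and Mozes, \cite{BM2}, lie at the other extreme: they have finite classifying spaces of dimension $2$. In that dimension $\FP_2$ implies $\FP_\infty$, so the higher finiteness properties cannot be separated there. Amir and Lazarovich, who construct simple lattices with torsion acting on complexes of higher dimension, point out that all the known finitely presented simple groups have cohomological dimension $2$ or $\infty$, and ask whether other values occur, \cite[Question 7.1]{AL}.

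We show that the finiteness properties are separated by simple groups of {\bf finite cohomological dimension}.

\medskip
{\bf Theorem \ref{maintheorem}:} Let $K$ be a finite connected simplicial complex and let $m\geq 2$. There is a simple group $G$ with $\cd G=m+2$ such that:
\begin{enumerate}
\item for all $R$ and all $n\geq 1$, $G$ is of type $\FP_n(R)$ if and only if $n\leq m$ and $\widetilde H_i(K,R)=0$ for all $i<n$;
\item $G$ is finitely presented if and only if $K$ is simply connected.
\end{enumerate}

Take for $K$ the sphere $S^n$, then the wedge of $S^n$ with a finite acyclic complex which is not simply connected, then a Moore space with first homology group $\Z/p$. We get:

\medskip
{\bf Corollary:} Let $2\leq n\leq m$ and let $p$ be a prime. There are simple groups of cohomological dimension $m+2$ of each of the following kinds:
\begin{enumerate}
\item of type $\F_n$ and not of type $\FP_{n+1}$;
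\item of type $\FP_n$, not of type $\FP_{n+1}$, and not finitely presented;
\item of type $\FP_m(\Z[1/p])$ and not of type $\FP_2(\Z/p)$.
\end{enumerate}

In particular the question of \cite{AL} has a positive answer. The following table compares the constructions:
$$
\begin{array}{l|c|c|c}
 & \cd & \F_n,\ \textrm{not } \FP_{n+1} & \FP_n,\ \textrm{not } \F_2\\ \hline
\textrm{\cite{BM2}} & 2 & \textrm{no} & \textrm{no}\\
\textrm{\cite{SWZ}} & \infty & \textrm{yes} & \textrm{no}\\
\textrm{\cite{LSW}} & \infty & \textrm{yes} & \textrm{yes}\\
\textrm{Theorem \ref{maintheorem}} & \textrm{any integer} \geq n+2 & \textrm{yes} & \textrm{yes}
\end{array}
$$
Two cases are not covered. A group of type $\FP_n$ and not $\FP_{n+1}$ has dimension at least $n+1$, and we do not reach this smallest value. Nor do we obtain a simple group of finite dimension and of type $\FP_\infty$ which is not finitely presented.

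\bigskip
The article is arranged as follows.

In section 1, we enlarge a right-angled Artin group to a group $P$ which commensurates a finitely generated free subgroup $B$. We then find a subgroup $Q$ of $P$ which is generated by conjugates of $B$ and has the finiteness properties of a Bestvina-Brady group. The group $P$ is a commensurating HNN extension, of the kind studied in \cite{LM} and \cite{Hughes}; for the commensurators of graph products, see \cite{Haglund}. The idea of deducing faithfulness from transitivity on the words of a given shape comes from Vorobets and Vorobets, \cite{VV}.

In section 2, we amalgamate $P$ along $B$ with a Burger-Mozes group $\Si$. We give a criterion under which every subgroup of $P*_B\Si$ generated by conjugates of $\Si$ is simple. The main step is the independence of the local actions on the Bass-Serre tree. It extends, to a tree which is not locally finite, the method of \cite[\S 3.3]{BM1}. Simple subgroups of the commensurator of a free group are also studied in \cite{BELRVW}.

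In section 3, we choose the amalgamation so that the criterion holds, and we prove the theorem.

\section{Right-angled Artin groups and commensurations}

\subsection{Right-angled Artin groups}

Let $L$ be a finite connected flag complex of dimension $m\geq 1$, with vertex set $V$. The right-angled Artin group $A(L)$ is generated by $V$, subject to the relations that adjacent vertices commute. It has cohomological dimension $m+1$. The group $\BB(L)$ is the kernel of the homomorphism $A(L)\to\Z$ which sends each generator to $1$. It is generated by the elements $uv^{-1}$ with $u,v$ adjacent, cf. \cite{BB}, \cite{DL}.\medskip\\
{\bf Inflation.} For $q\geq 2$, let $L[q]$ be the flag complex with vertices $v_i$, $v\in V$, $1\leq i\leq q$, in which $u_i$ and $v_j$ are adjacent if and only if $u$ and $v$ are adjacent. Thus $A(L[q])$ is the graph product over $L$ of free groups of rank $q$. By \cite[Th. 6.2]{BWW} there is a homotopy equivalence:
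\begin{equation}\label{inflation}
L[q]\simeq L\vee\bigvee_{\sigma}\ \bigvee_{(q-1)^{|\sigma|}}\mathrm{susp}^{|\sigma|}(\mathrm{lk}\,\sigma),
\end{equation}
where $\sigma$ runs through the non-empty simplices of $L$, $|\sigma|$ is the number of vertices of $\sigma$, and $\mathrm{susp}^{k}(\emptyset)=S^{k-1}$.

\begin{lem}\label{dimBB}
For $q\geq2$ we have $\cd \BB(L[q])=m+1$.
\end{lem}
\proof The upper bound comes from $A(L[q])$. If $\sigma$ is an $m$-simplex of $L$, then $\sigma[q]$ is homotopy equivalent to a non-trivial wedge of $m$-spheres. By (\ref{BB}), the subgroup $\BB(\sigma[q])$ is of type $\FP_m$ and not $\FP_{m+1}$, so its dimension is greater than $m$. \qed
\medskip\\
{\bf Words and shapes.} In the rest of this section, $\Ga=A(L[4])$. The letter $v_i^{\varepsilon}$ has {\it type} $v$, {\it label} $i$ and {\it sign} $\varepsilon=\pm1$. Two types {\it interact} if they are equal or non-adjacent. The {\it shape} of a word is the sequence of the types and signs of its letters.

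A word is {\it reduced} if it has no subword $xwx^{-1}$ in which $x$ is a letter and all the letters of $w$ have types adjacent to that of $x$. By the normal form theorem, \cite{Green}, the reduced words are the geodesic words, and two reduced words which represent the same element differ by commutations. Commutations do not change the subsequence of letters of a given type. Hence distinct reduced words of the same shape represent distinct elements. When we append a letter of given type and sign to a reduced word, at most one label is forbidden. Therefore each shape of length $n$ is the shape of at least $3^n$ reduced words.

Let $X$ be the Cayley graph of $\Ga$, with the oriented edges $g\to gv_i$ and the left action of $\Ga$. Its valence is $8|V|$. We identify words with paths issuing from the vertex $1$.

\subsection{Commensurating automorphisms of $X$}

Let $v\in V$, $\pi\in\Sym(4)$, $\eta\in\Z/2$, and let $\chi:\Ga\to\Z/2$ be a homomorphism. We allow three kinds of data:
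\begin{enumerate}
\item[(a)] $\chi=0$ and $\eta=0$;
\item[(b)] $\chi$ is the exponent sum of a single generator $u_j$, where $u$ interacts with $v$; $\eta=1$; and $\pi(j)=j$ if $u=v$;
\item[(c)] $\chi$ is the total exponent sum of the generators of type $v$, and $\eta$ is arbitrary.
\end{enumerate}
Write the new letter $v_{\pi(i)}$ on the edge $g\to gv_i$ if $\chi(g)=\eta$, and leave the letters on all the other edges unchanged. For $g\in\Ga$, let $f(g)\in\Ga$ be the product of the new letters along a path from $1$ to $g$.

\begin{lem}\label{automorphisms}
The map $f$ is a well defined automorphism of $X$. It fixes $1$ and preserves the types and the orientations of the edges. For $\gamma\in\ker\chi$ we have $f\gamma f^{-1}=f(\gamma)$ in $\Aut(X)$.
\end{lem}
\proof In all three cases, $\chi$ vanishes on the generators whose type is adjacent to $v$. So opposite sides of a commutation square receive the same new letter, and $f(g)$ does not depend on the path.

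At each vertex, each generator occurs exactly once as the new letter of an outgoing edge. The same is true for the incoming edges. Indeed, $\chi(gv_i^{-1})$ does not depend on $i$, except in case (b) with $u=v$; there the only exceptional label is $j$, and $\pi$ fixes it. It follows that $f$ induces a bijection on the words of each shape. Hence it maps each ball centred at $1$ onto itself. As the balls are finite, $f$ is an automorphism.

Finally, the new letters are invariant under translation by $\gamma\in\ker\chi$, which gives $f(\gamma g)=f(\gamma)f(g)$. \qed

\begin{prop}\label{transitive}
The group generated by the automorphisms of kinds (a), (b), (c) acts transitively on the reduced words of each shape.
\end{prop}
\proof We induct on the length $n$ of the shape. Let $v$ be the type of its last letter. It suffices to find one reduced prefix $w$ of length $n-1$ whose stabilizer is transitive on the labels allowed at position $n$. If no earlier type interacts with $v$, the maps of kind (a) do this for any prefix.

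Otherwise, let $j<n$ be the last position whose type $u$ interacts with $v$. Let $w$ be the prefix which has label $3$ at position $j$, label $1$ on the other positive letters, and label $2$ on the other negative letters. It is reduced, since no letter occurs in it together with its inverse. Apply a map of kind (b), with $\chi$ the exponent sum of $u_3$. Before position $j$ we have $\chi=0$. The letter at position $j$ is unchanged, and there is no letter of type $v$ between positions $j$ and $n$. So $w$ is fixed, and $\pi$ is applied to the last label.

If $u\neq v$, then $\pi$ is arbitrary and we are done. If $u=v$, the labels $1,2,4$ lie in one orbit. When the signs at positions $j$ and $n$ are opposite, the label $3$ is not allowed. When they are equal, the origins of the oriented edges at these two positions have different values under the homomorphism $\chi$ of kind (c). Let $\eta$ be the value at position $n$, and let $\pi=(3\;4)$. The resulting map fixes $w$ and exchanges the last labels $3$ and $4$. \qed

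\subsection{The groups $P$ and $Q$}\label{PQ}

{\bf The group $P$.} Let $\mathcal F$ be the finite family consisting of the maps $f$ above, with $\Ga_f=\ker\chi$, and of the automorphism $\iota$ of $\Ga$ which inverts every generator, with $\Ga_\iota=\Ga$. The map $\iota$ is an automorphism of $X$ which preserves the types and reverses all the orientations. The subgroups $\Ga_f$ and $f(\Ga_f)$ have the same number of orbits on the vertices of $X$, so they have the same finite index in $\Ga$. For an integer $r\geq1$, which will be chosen in section 3, we form the multiple HNN extension:
$$
P=\big\langle\, \Ga,\ t_f\ (f\in\mathcal F),\ z_1,\ldots,z_r \ \big|\ t_f\gamma t_f^{-1}=f(\gamma)\ (\gamma\in\Ga_f),\ [z_i,\Ga]=1 \,\big\rangle.
$$
It acts on $X$, with $t_f$ acting as $f$ and $z_i$ acting trivially. Let $B$ be the stabilizer of the vertex $1$, and let $B_g=gBg^{-1}$ be that of the vertex $g$. Then $P=\Ga B=B\Ga$ and $\Ga\cap B=1$. Since $X$ is locally finite and connected, $B$ is {\it commensurated} in $P$: it meets each of its conjugates in a subgroup of finite index.

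Let $T$ be the Bass-Serre tree of the HNN extension. It is locally finite, its vertex set is $P/\Ga$, and it has a $P$-invariant orientation. The group $B$ acts simply transitively on its vertices. Hence $B$ is free on the finite set $I$ of those $b\in B$ for which there is an oriented edge from $\Ga$ to $b\Ga$. We have
$$
I=I_0\amalg\{z_1,\ldots,z_r\},\qquad |I_0|=c:=\sum_{f\in\mathcal F}[\Ga:\Ga_f].
$$
The number $c$ does not depend on $r$. The group $\Ga$ permutes the outgoing edges at the vertex $\Ga$, and also the incoming ones, and it fixes those given by the $z_i$. So for $\gamma\in\Ga$, $b\in I_0$ and $\varepsilon=\pm1$ we can write:
\begin{equation}\label{exchange}
\gamma b^{\varepsilon}=b'^{\,\varepsilon}\gamma'\qquad\textrm{with}\quad b'\in I_0,\quad \gamma'\in\Ga.
\end{equation}

\begin{lem}\label{core}
No non-trivial subgroup of $\Ga$ is normalized by $B$.
\end{lem}
\proof Let $\gamma\neq1$ lie in such a subgroup, and let $b\in B$ fix the vertex $\gamma$. The element $b\gamma b^{-1}$ lies in $\Ga$ and sends $1$ to $\gamma$, so it equals $\gamma$. Thus $b$ fixes all the vertices $\gamma^k$, and their $B$-orbits have bounded size. But $B$ contains the $t_f$, so by Proposition \ref{transitive} the orbit of a vertex at distance $n$ from $1$ has at least $3^n$ elements. As $\Ga$ is torsion-free, this is a contradiction. \qed
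\medskip\\
{\bf The group $Q$.} For $v\in V$, the elements of even length in the free group $\langle v_1,\ldots,v_4\rangle$ form a subgroup of index $2$. By Schreier's method, it is free on the seven elements
\begin{equation}\label{basis}
v_iv_1\quad(1\leq i\leq 4),\qquad v_1v_i\quad(2\leq i\leq4).
\end{equation}
Let $\Ga^{\rm ev}$ be the subgroup of $\Ga$ generated by all these subgroups. By the normal form theorem it is their graph product, so $\Ga^{\rm ev}\cong A(L[7])$. Let $h:\Ga\to\Z$ send each generator to $1$. Since $h$ takes the value $2$ on the elements (\ref{basis}), we have:
$$
H:=\Ga^{\rm ev}\cap\ker h\cong\BB(L[7]).
$$
The group $H$ is generated by the elements $(u_iu_k)(v_lv_j)^{-1}$ with $u,v$ adjacent.

Every element of $P$ preserves the types of the edges of $X$, so it permutes the left cosets of $\Ga^{\rm ev}$. It preserves all the orientations or reverses them all, so it permutes the level sets of $h$. Hence it permutes the left cosets of $H$. Let $Q$ be the stabilizer in $P$ of the set of vertices $H$. An element $p\in P$ lies in $Q$ if and only if $p\cdot1\in H$. Thus $Q=HB$ and $Q\cap\Ga=H$.

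\begin{prop}\label{groupQ}
Let $\mathcal G$ be the finite set consisting of $1$ and the elements $u_iv_j^{-1}$ with $u,v$ adjacent.
\begin{enumerate}
\item $Q$ is the subgroup of $P$ generated by the $B_g$, $g\in\mathcal G$.
\item $Q$ is of type $\FP_n(R)$, resp. finitely presented, if and only if $H$ is.
\item $\cd Q=m+2$.
\end{enumerate}
\end{prop}
\proof 1. Let $g=u_iv_j^{-1}\in\mathcal G$ and $p\in B_g$. The path $v_ju_i^{-1}$ from $g$ to $1$ is sent by $p$ to a path $v_l^{\varepsilon}u_k^{-\varepsilon}$ issuing from $g$. So
$$
p\cdot1=(u_iu_k^{-\varepsilon})(v_j^{-1}v_l^{\varepsilon})\in H,
$$
and $B_g\subseteq Q$. Using $\iota$ and the maps of kind (a), we see that all the values of $k,l,\varepsilon$ occur. A subgroup which contains $B$ and $p$ also contains $p\cdot 1$, viewed as an element of $\Ga$. With $\varepsilon=-1$ we obtain the generators of $H$.

2. Consider the full simplex on the vertex set $H$. Filter it by the subcomplexes consisting of the simplices of diameter $\leq k$ in $X$. Both $H$ and $Q$ are finitely generated and act cocompactly on each of these subcomplexes. The stabilizers of simplices are trivial in $H$. In $Q$ they are commensurable with $B$, hence of type $\F_\infty$. By Brown's criteria, \cite[Th. 2.2 and 3.2]{Brown}, either group is of type $\FP_n(R)$ if and only if the direct systems of the groups $\widetilde H_i(-,R)$, $i<n$, of the filtration are essentially trivial. Likewise, either group is finitely presented if and only if the direct system of the fundamental groups is essentially trivial. These conditions do not involve the group.

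3. The group $Q$ acts on the tree $T$ with vertex stabilizers conjugate to $H$, and it contains $H\times\langle z_1\rangle$. So $\cd Q=\cd H+1$, and we apply Lemma \ref{dimBB}. \qed

\section{Burger-Mozes groups and amalgamated products}

\subsection{Burger-Mozes groups}

Let $U(d)^+$ be the type-preserving subgroup of the universal group of automorphisms of the $d$-regular tree with local action $\Alt(d)$, cf. \cite[\S 3.2]{BM1}.

\begin{theo}\label{BM} (M. Burger and S. Mozes) For all sufficiently large even integers $d$ and $d'$, there is a torsion-free simple cocompact lattice $\Si$ in $U(d)^+\times U(d')^+$ with dense projections.
\end{theo}
\proof See \cite[\S 6, Th. 6.4 and 6.5]{BM2}. \qed\medskip

We take $d\geq6$ and consider the action of $\Si$ on the $d$-regular tree. It gives a decomposition $\Si=B*_EB'$, where $B$ and $B'$ are the stabilizers of two adjacent vertices. The group $B$ is commensurated in $\Si$. It acts freely and cocompactly on the $d'$-regular tree, so it is free of finite rank at least $d'/2$. The group $\Si$ has a finite classifying space of dimension $2$.

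By density, the action of $B$ on the edges at its fixed vertex is a surjection
$$
\theta:B\longrightarrow\Alt(d).
$$
Also by density, the pointwise stabilizer in $\Si$ of an edge, or of the star of a vertex, induces at the leaves of this subtree the full product of the groups $\Alt(d-1)$.

\begin{defi}
A finite group is {\rm small} if it has no subquotient isomorphic to $\Alt(d-1)$.
\end{defi}
Subgroups, quotients and extensions of small groups are small.

\begin{lem}\label{finite}
Let $\varphi_i:J\to A_i$, $1\leq i\leq k$, be surjective homomorphisms, each $A_i$ being $\Alt(d-1)$ or $\Alt(d)$. Let $\varphi:J\to\prod A_i$ be their product.
\begin{enumerate}
\item If $k=2$ and $\varphi$ is not surjective, its image is the graph of an isomorphism, and $\ker\varphi_1=\ker\varphi_2$.
\item If all the maps $(\varphi_i,\varphi_j)$, $i\neq j$, are surjective, then so is $\varphi$.
\item If $\varphi$ is surjective, then so is its restriction to any normal subgroup $N$ such that $J/N$ is small.
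\end{enumerate}
\end{lem}
\proof The first assertion is Goursat's lemma. For the second, fix $i$. Each $\ker\varphi_j$, $j\neq i$, maps onto the perfect group $A_i$. So does their iterated commutator, which lies in all of them. For the third, $\varphi(J)/\varphi(N)$ is small and is a product of some of the $A_i$, so it is trivial. \qed

\subsection{Independence of the local actions}

In the rest of this section, $P$ is any group which contains $B$ as a commensurated subgroup and satisfies the following conditions:\medskip\\
{\bf (C1)} The group $B$ acts on each of its orbits in $P/B$ through a small group.\smallskip\\
{\bf (C2)} For every $g\in P-B$, the map
$$
B\cap gBg^{-1}\longrightarrow\Alt(d)\times\Alt(d),\qquad b\longmapsto(\theta(b),\theta(g^{-1}bg)),
$$
is surjective.\medskip\\
{\bf The tree $\T$.} Put $\La=P*_B\Si$. It is the fundamental group of a path of groups with vertex groups $P,B,B'$ and edge groups $B,E$. Let $\T$ be the Bass-Serre tree of this path. Its vertices of types $P$, $B$, $B'$ will be called {\it blocks}, {\it black nodes} and {\it white nodes}. An edge which joins two nodes is {\it inner}. Every node lies on $d$ inner edges. A black node lies on one further edge, which leads to a block. The inner edges form disjoint copies of the tree of $\Si$.

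For a vertex or a subtree $S$ of $\T$, we denote by $\La_S$ its pointwise stabilizer. For a node $x$, let $\theta_x$ be the action of $\La_x$ on the inner edges at $x$. The group $B$ is commensurated in $\La$, so all the stabilizers of nodes are commensurable.

\begin{defi}
A finite subtree $S$ of $\T$ with at least one edge is {\rm full} if it contains all the inner edges at each node which has valence $\geq2$ in $S$. An {\rm end} of $S$ is a node which has valence $1$ in $S$. For an end $x$, let $A_x$ be the alternating group on the inner edges at $x$ which are not in $S$. A set $Y$ of ends is {\rm independent} in $S$ if the map $(\theta_y)_{y\in Y}:\La_S\to\prod_{y\in Y}A_y$ is surjective.
\end{defi}

Each $A_x$ is $\Alt(d-1)$ or $\Alt(d)$. A finite union of full subtrees which have an edge in common is full. For two distinct nodes $x,y$, let $S(x,y)$ be the geodesic from $x$ to $y$ together with all the inner edges at its interior nodes. This is the smallest full subtree containing $x$ and $y$. Its diameter is $\dist(x,y)$, and $x,y$ are among its ends.

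\begin{lem}\label{pruning}
Let $S_0\subsetneq S$ be full subtrees, and let $Y$ be a set of nodes which are ends of both. There is a full subtree $S'$, with $S_0\subseteq S'\subsetneq S$, for which one of the following holds:
\begin{enumerate}
\item $\La_S$ contains a normal subgroup of $\La_{S'}$ with small quotient;
\item $\La_S=\La_{S'}\cap\ker\theta_z$, where $z\notin Y$ is an end of $S'$ such that $\dist(y,z)<\mathrm{diam}\,S$ for all $y\in Y$.
\end{enumerate}
In the first case, $Y$ is independent in $S$ if it is independent in $S'$. In the second case, $Y$ is independent in $S$ if $Y\cup\{z\}$ is independent in $S'$.
\end{lem}
\proof Let $u$ be a vertex of $S$ at maximal distance from $S_0$. It is a leaf of $S$. Let $z$ be its neighbour in $S$.
\begin{enumerate}
\item[$\bullet$] $z$ is a block: remove $u$. The group $\La_{S'}$ fixes another neighbour of $z$, so by {\bf (C1)} it acts on the orbit of $u$ through a small group. We are in the first case.
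\item[$\bullet$] $z$ is a node of valence $\geq2$ in $S_0$: then $u$ is the block adjacent to $z$. Removing $u$ does not change the stabilizer, and we are in the first case.
\item[$\bullet$] $z$ is an end of $S_0$ or a node outside $S_0$: the neighbours of $z$ in $S$ which are farther from $S_0$ than $z$ are leaves. Remove them all. Then $z$ becomes an end. It was not an end of $S$, so $z\notin Y$ and $S$ contains all the inner edges at $z$. As $\dist(y,z)=\dist(y,u)-1$ for $y\in Y$, we are in the second case.
\end{enumerate}
The last two assertions follow from Lemma \ref{finite}.(3) and from the definition, respectively. \qed

\begin{prop}\label{independence}
In a full subtree, every set of ends is independent.
\end{prop}
\proof For a single edge, this follows from the density properties of $\Si$ recalled above. Let $\ell\geq2$, and assume the proposition for the full subtrees of diameter $<\ell$.\medskip\\
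{\bf Step 1.} {\it In a full subtree $S$ of diameter $\leq\ell$, a set $Y$ of ends at mutual distances $<\ell$ is independent.}

We induct on the number of vertices of $S$. By Lemma \ref{finite}.(2), we may assume that $Y=\{x\}$ or $Y=\{x,y\}$. Let $S_0$ be the edge of $S$ at $x$, resp. the tree $S(x,y)$. It has diameter $<\ell$, so $Y$ is independent in $S_0$. If $S\neq S_0$, we apply Lemma \ref{pruning} and the induction hypothesis for $S'$.\medskip\\
{\bf Step 2.} {\it Two nodes $x,y$ at distance $\ell$ are independent in $S=S(x,y)$.}

If $\ell=2$, the middle vertex is a block or a node. We use {\bf (C2)} in the first case, and the density property for a star in the second.

Let $\ell\geq3$, and suppose that the assertion fails. By Step 1, $\theta_x$ and $\theta_y$ map $\La_S$ onto $A_x$ and $A_y$. So Lemma \ref{finite}.(1) gives:
\begin{equation}\label{linked}
\La_S\cap\ker\theta_x=\La_S\cap\ker\theta_y.
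\end{equation}
Let $x=x_0,x_1,\ldots,x_\ell=y$ be the geodesic.

Assume first that an edge $\{x_i,x_{i+1}\}$ with $i>\ell/2$ is inner. The proposition holds for $S(x,x_i)$, so some $k\in\La_{S(x,x_i)}$ moves this edge. Put $y'=ky$. The tree $S^+=S\cup kS$ is full, of diameter $\ell$, and $y,y'$ are ends of it at distance $2(\ell-i)<\ell$. Since $k$ fixes $x$, the equality (\ref{linked}) and its conjugate by $k$ show that $\theta_y$ and $\theta_{y'}$ have the same kernel on $\La_{S^+}$. This contradicts Step 1.

The same argument applies with $x$ and $y$ exchanged. Hence every inner edge $\{x_i,x_{i+1}\}$ satisfies $\ell/2-1\leq i\leq\ell/2$. In particular the first edge is not inner. So $x_1$ is a block, $x_2$ is black, and $\{x_2,x_3\}$ is inner, which gives $4\leq\ell\leq6$. Then $x_3$ is white, so $\{x_3,x_4\}$ is inner and $\ell=6$. The geodesic is therefore
$$
x,\ \beta,\ e,\ w,\ e',\ \beta',\ y,
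$$
where $\beta,\beta'$ are blocks, $e,e'$ are black and $w$ is white. After a conjugation we may assume that $\La_e=B$ and $\La_w=B'$. We exclude this last case by using the simplicity of $\Si$.

Let $S^*$ be the union of the finitely many translates of $S$ under $\La_w$. It is a full subtree contained in the ball of radius $3$ about $w$. The group $N=\La_{S^*}$ is normal in $\La_w$. The set $\Omega=\La_wx\cup\La_wy$ consists of ends of $S^*$. Say that $a,a'\in\Omega$ are equivalent if $\theta_a$ and $\theta_{a'}$ have the same kernel on $N$. This relation is $\La_w$-invariant. Let $C$ be the class of $x$. It contains $y$ by (\ref{linked}). By Step 1, $\theta_x(N)=A_x$, and $x$ is the only element of $C$ adjacent to $\beta$. Put:
$$
J=\La_e\cap\La_x,\qquad J'=\{k\in\La_w;\ kC=C\},\qquad E_1=\La_w\cap\La_x.
$$
By {\bf (C2)}, $J$ is transitive on the inner edges at $e$. The group $J'$ contains $\La_w\cap\La_x$ and $\La_w\cap\La_y$. By the proposition for $S(x,w)$ and $S(y,w)$, these two subgroups induce at $w$ the groups $\Alt(d-1)$ fixing $e$ and $e'$ respectively. So $J'$ is transitive on the edges at $w$. An element of $J'$ which fixes $e$ fixes $\beta$, hence fixes $x$. Thus
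$$
J\cap E=J'\cap E=E_1,
$$
and $J,J'$ generate a subgroup $J*_{E_1}J'$ of $\Si=B*_EB'$. This subgroup is transitive on the edges of the tree of $\Si$, and $E_1$ has finite index in $E$. So it has finite index in the infinite simple group $\Si$, and we get $\Si=J*_{E_1}J'$.

Now $J'$ acts by conjugation on $N/(N\cap\ker\theta_x)\cong A_x$, and $J$ acts on $A_x$ by conjugation through $\theta_x$. The two actions agree on $E_1$, and they are non-trivial on $N\subseteq E_1$. They define a non-trivial homomorphism from $\Si$ to the finite group $\Aut(A_x)$, a contradiction.\medskip\\
{\bf Step 3.} Let $S$ be any full subtree of diameter $\leq\ell$. We induct on its number of vertices. By Step 1 and Lemma \ref{finite}.(2), it suffices to treat two ends $x,y$ at distance $\ell$. If $S=S(x,y)$, this is Step 2. Otherwise we apply Lemma \ref{pruning} with $S_0=S(x,y)$, and the induction hypothesis for $S'$. \qed

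\subsection{Simple subgroups of $\La$}

\begin{theo}\label{faithful}
No non-trivial element of $\La$ centralizes a subgroup of finite index in $B$.
\end{theo}
\proof The elements which centralize such a subgroup form a subgroup $D$ of $\La$. It is normal, because $B$ is commensurated.

Let $o$ be the black node with stabilizer $B$. By Proposition \ref{independence}, if the geodesic from $o$ to a vertex $x$ contains $j$ inner edges, then the $B$-orbit of $x$ has at least $(d-1)^j$ elements. Among any three consecutive edges of a geodesic, one is inner. Hence the fixed set of a subgroup of finite index in $B$ is a non-empty bounded subtree. Its centralizer preserves this subtree, and so fixes a vertex. Thus every element of $D$ is conjugate into $\Si$ or into $P$.

Since $B$ is a non-abelian free group, $D\cap B=1$. Since $\Si$ is simple, it follows that $D\cap\Si=1$. Finally, let $g\in D\cap P$ and $b\in B\cap gBg^{-1}$. The elements $b$ and $g^{-1}bg$ of the free group $B$ have the same $k$-th power for some $k\geq1$, so they are equal. By {\bf (C2)} we must have $g\in B$, hence $g=1$. \qed

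\begin{cor}\label{simple}
Every subgroup $G$ of $\La$ which is generated by a non-empty family of conjugates of $\Si$ is simple.
\end{cor}
\proof Let $N$ be a normal subgroup of $G$ containing an element $a\neq1$. Let $g\Si g^{-1}$ be a member of the family, and put $B_1=gBg^{-1}$. The subgroup $B_1\cap a^{-1}B_1a$ is commensurable with $B$. By Theorem \ref{faithful}, it contains an element $b$ which does not commute with $a$. Then $aba^{-1}b^{-1}$ is a non-trivial element of $N\cap B_1$. Hence $N$ contains the simple group $g\Si g^{-1}$. This holds for every member of the family, so $N=G$. \qed

\section{Main theorem}

We first glue the groups of the two preceding sections, and then describe the resulting simple group as an amalgam. We use the notation of \S\ref{PQ}.

\begin{prop}\label{gluing}
One can choose the integer $r$, the group $\Si$, and an identification of the free subgroup $B$ of $P$ with the vertex group $B$ of $\Si$, so that {\bf (C1)} and {\bf (C2)} hold.
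\end{prop}
\proof Choose $d\geq6$ as in Theorem \ref{BM}, such that $d-1>8|V|$ and such that $A=\Alt(d)$ has at least $c$ elements. Then choose $d'$ so large that the vertex group of $\Si$ has rank $\rho\geq c+|A|$. Put $r=\rho-c$.

Since $r\geq|A|$, a basis of this vertex group contains $r$ elements whose images under $\theta$ generate $A$. Multiplying the other $c$ basis elements by words in these, we can arrange that their images are pairwise distinct. We identify the resulting basis with $I$, in such a way that:
\begin{equation}\label{choice}
\theta(z_1),\ldots,\theta(z_r)\ \textrm{generate}\ A,\qquad \theta\ \textrm{is injective on}\ I_0.
\end{equation}
{\bf (C1)} The set $P/B$ is the vertex set of $X$. The group induced by $B$ on a ball centred at $1$ has a subnormal series whose quotients embed in $\Sym(8|V|)$. It is therefore small.\medskip\\
{\bf (C2)} For a finite set $\Omega$ of vertices of $X$ containing $1$, let $B(\Omega)$ be its pointwise stabilizer. By {\bf (C1)} and Lemma \ref{finite}.(3), we have $\theta(B(\Omega))=A$. Let $M$ be the set of the $p\in P$ for which there are $\alpha_p\in\Aut(A)$ and a finite set $\Omega\supseteq\{1,p^{-1}\cdot1\}$ such that:
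$$
\theta(pbp^{-1})=\alpha_p(\theta(b))\qquad\textrm{for all}\quad b\in B(\Omega).
$$
Since $\Omega$ can be enlarged at will, $\alpha_p$ is unique, $M$ is a subgroup, and $p\mapsto\alpha_p$ is a homomorphism. The group $M$ contains $B$, and for $b\in B$ the automorphism $\alpha_b$ is the conjugation by $\theta(b)$. If {\bf (C2)} fails for $g$, then $g^{-1}\in M$ by Lemma \ref{finite}.(1). So we have to prove that $M=B$. As $M=(M\cap\Ga)B$, this amounts to $M\cap\Ga=1$.

Let $\gamma\in M\cap\Ga$. The $z_i$ lie in every $B(\Omega)$ and commute with $\gamma$. By (\ref{choice}), $\alpha_\gamma$ is the identity. Let $b\in I_0$, $\varepsilon=\pm1$, and write $\gamma b^{\varepsilon}=b'^{\,\varepsilon}\gamma'$ as in (\ref{exchange}). Then $\gamma'\in M\cap\Ga$, so $\alpha_{\gamma'}$ is the identity too, and $\alpha_b=\alpha_{b'}$. The centre of $A$ is trivial, so $\theta(b)=\theta(b')$, and $b=b'$ by (\ref{choice}). Hence $b^{-\varepsilon}\gamma b^{\varepsilon}\in M\cap\Ga$. We have shown that $B$ normalizes $M\cap\Ga$, and Lemma \ref{core} gives $M\cap\Ga=1$. \qed\medskip

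We fix such a choice. Let $G$ be the subgroup of $\La=P*_B\Si$ generated by the conjugates $g\Si g^{-1}$, $g\in\mathcal G$, where $\mathcal G$ is the finite set of Proposition \ref{groupQ}.

\begin{prop}\label{structure}
The group $G$ is simple, and $\cd G=m+2$. It is of type $\FP_n(R)$, resp. finitely presented, if and only if $\BB(L[7])$ is.
\end{prop}
\proof Simplicity follows from Proposition \ref{gluing} and Corollary \ref{simple}.

By Proposition \ref{groupQ}.(1), $G$ contains $Q$. Let $g_1,\ldots,g_s\in\mathcal G$ represent the distinct $Q$-orbits of vertices of $X$ which meet $\mathcal G$, and put $\Si_i=g_i\Si g_i^{-1}$. Each $g\Si g^{-1}$, $g\in\mathcal G$, is conjugate under $Q$ to some $\Si_i$. So $G$ is a quotient of the tree product $\widetilde G$ obtained by amalgamating each $\Si_i$ with $Q$ along $B_{g_i}$.

An element of $\widetilde G-Q$ can be written $q_0\sigma_1q_1\cdots\sigma_tq_t$, with $t\geq1$, $q_j\in Q$ and $\sigma_j\in\Si_{i_j}-B_{g_{i_j}}$, in such a way that $q_j\notin B_{g_{i_j}}$ whenever $0<j<t$ and $i_j=i_{j+1}$. Since the $g_i$ lie in distinct $Q$-orbits, we then have
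$$
g_{i_j}^{-1}q_j\,g_{i_{j+1}}\in P-B\qquad\textrm{for all}\quad 0<j<t.
$$
By the normal form theorem for $P*_B\Si$, the image of this element in $\La$ is non-trivial. Therefore $G=\widetilde G$.

The edge groups of this tree product are finitely generated free groups, and the $\Si_i$ have finite classifying spaces of dimension $2$. Hence $\cd G=\cd Q$. Moreover, a finite tree product with such edge groups is of type $\FP_n(R)$, resp. finitely presented, if and only if all its vertex groups are; see \cite[Prop. 2.13]{Bieri} and \cite{HW}. It remains to apply Proposition \ref{groupQ}. \qed

\begin{theo}\label{maintheorem}
Let $K$ be a finite connected simplicial complex and let $m\geq 2$. There is a simple group $G$ with $\cd G=m+2$ such that:
\begin{enumerate}
\item for all $R$ and all $n\geq 1$, $G$ is of type $\FP_n(R)$ if and only if $n\leq m$ and $\widetilde H_i(K,R)=0$ for all $i<n$;
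\item $G$ is finitely presented if and only if $K$ is simply connected.
\end{enumerate}
\end{theo}
\proof A regular neighbourhood of $K$ in a Euclidean space of large dimension is a compact triangulated PL manifold with boundary, of dimension $>m$, homotopy equivalent to $K$. Let $L_0$ be its $m$-skeleton. The link in $L_0$ of a non-empty simplex $\sigma$ is the $(m-|\sigma|)$-skeleton of a sphere or a ball of larger dimension. So it is $(m-|\sigma|-1)$-connected, with the convention that the empty set is $(-2)$-connected.

Let $L$ be the barycentric subdivision of $L_0$. It is a connected flag complex of dimension $m$. Its links satisfy the same connectivity condition, because the link of a chain $\sigma_0<\cdots<\sigma_j$ is the join of a sphere of dimension $\dim\sigma_j-j-1$ with the subdivided link of $\sigma_j$.

It follows that, in the decomposition (\ref{inflation}) of $L[7]$, all the summands other than $L$ are $(m-1)$-connected, and those given by the $m$-simplices are $m$-spheres. Since $m\geq2$, we obtain:
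$$
\pi_1(L[7])\cong\pi_1(K),\qquad \widetilde H_i(L[7],R)\cong\widetilde H_i(K,R)\ \ (i<m),\qquad \widetilde H_m(L[7],R)\neq0.
$$
Let $G$ be the group attached to $L$ by Proposition \ref{structure}. It is simple, of cohomological dimension $m+2$, and the assertions 1 and 2 follow from (\ref{BB}) applied to $L[7]$. \qed

\end{document}
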